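\documentclass[runningheads,a4paper]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\clip}{\mathop{\mathrm{clip}}}
\newcommand{\mass}{\mathop{\mathrm{mass}}\nolimits}
\newcommand{\slk}{\mathop{\mathrm{sl}}\nolimits}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}

\title{Exponential Lower Bounds for Resolution over Linear Inequalities
with Polynomial Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Exponential Lower Bounds for Resolution over Linear Inequalities}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
SMT solvers for linear integer arithmetic branch on inequalities that do not
occur in the input and learn clauses over them. Interpolating such a proof
takes one auxiliary value for every mixed literal of a clause, so the
interpolation method has given no lower bounds for proofs with wide, reusable
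clauses. In this paper, we show that after a random restriction a few values
suffice, however wide the clause is. We obtain explicit CNF formulae in $n$
variables, of size polynomial in $n$, whose refutations have length
$2^{n^{\Omega(1)}}$ for every polynomial bound on the coefficients. There is no
restriction on the width of clauses, the depth of the proof, or the reuse of
clauses. This is an exponential lower bound for Kraj\'{\i}\v{c}ek's DAG-like
system R(CP) with polynomially bounded coefficients.
\end{abstract}

%----------------------------------------
\section{Introduction}
%----------------------------------------

A solver for linear integer arithmetic proves unsatisfiability by resolution on
linear inequalities. Many of these inequalities are created by the solver, as
cuts or as branches on linear combinations of variables~\cite{DDA}. If the
variables are divided between two parts $A$ and $B$, such a literal may be
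\emph{mixed}, i.\,e., it may contain variables of both parts.

Christ, Hoenicke, and Nutz~\cite{CHN} showed how to interpolate these proofs
without restricting the solver. They split every mixed inequality by an
auxiliary variable, which stands for the value that $A$ has to communicate to
$B$. A clause with $w$ mixed literals then needs $w$ such values. It is natural
to ask how much a proof can gain from having many mixed literals in one clause.

This question is the obstacle in a long-standing problem. Interpolation is the
classical method for proving that arithmetic proofs must be long, and it works
as long as each line needs little communication. Resolution over linear
inequalities was introduced as the system R(CP) by Kraj\'{\i}\v{c}ek in
1998~\cite{Kra98}, who proved a lower bound for narrow clauses and small
coefficients. An exponential lower bound for clauses of arbitrary width has
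remained open~\cite{HS26}, as far as we know even for the coefficients $0$ and
$\pm1$.

In this paper, we prove such a bound for polynomially bounded coefficients
(Theorem~\ref{thm:main}). It applies to every solver whose proofs consist of
resolution steps and Farkas lemmas over the input variables, with coefficients
of this magnitude. The heuristics for branching, cutting, learning, and
restarting are irrelevant. The case of unbounded coefficients remains open.

The proof uses the fact that the negation of a clause is a convex set. A random
point of the cube is very unlikely to lie in a polytope and be close to many
independent facets (Section~\ref{sec:tight}). Hence, the values of a few linear
forms determine all nearly tight literals up to much smaller remainders. We
repeat this on the remainders until nothing is left. As a result, the number of
auxiliary values per clause is polylogarithmic in the length of the proof
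(Section~\ref{sec:few}). So few values are not enough to refute our formulae
(Section~\ref{sec:lower}).

\subsubsection*{Related Work.}

Bonet, Pitassi, and Raz~\cite{BPR} use interpolation to prove exponential lower
bounds for cutting planes with small coefficients. Pudl\'ak~\cite{Pud} removes
the condition on the coefficients. In these proofs a line is a single
inequality. For R(CP) with clause width $w$ and coefficients up to $W$,
Kraj\'{\i}\v{c}ek~\cite{Kra98} obtains the bound
$2^{n^{\Omega(1)}}/W^{O(w\log^2 n)}$, which is trivial for wide clauses. Hirsch
and Kojevnikov~\cite{HK} show that the system has short proofs of the Tseitin
formulae. Robere et al.~\cite{RKG} relate resolution with new theory literals to
SMT solvers.

More is known about tree-like R(CP), which corresponds to Stabbing
Planes~\cite{SP}. Kojevnikov~\cite{Koj} treats narrow clauses,\footnote{The
abstract of the preliminary report (ECCC TR07-010) also announces a bound that
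does not depend on the width. Later work~\cite{FGI} cites the result for
tree-like proofs, and \cite{HS26} lists the DAG-like problem as open.} Fleming
et al.~\cite{FGI} treat quasi-polynomial coefficients, and Gl\"aser and
Pfetsch~\cite{GP} treat arbitrary coefficients. Tree-like proofs cannot reuse a
learned clause.

For DAG-like resolution over linear \emph{equations}, Part and
Tzameret~\cite{PT} prove lower bounds for instances that are not in CNF.
Braun~\cite{Braun} and Pang~\cite{Pang} recently obtained exponential bounds for
CNF formulae over fixed prime fields. Their methods are algebraic and we do not
use them.

Two of our three ingredients adapt known techniques. Lemma~\ref{lem:switch} is a
switching lemma for the pigeonhole principle in the style of~\cite{KPW,PBI},
proved by Razborov's encoding method~\cite{Beame}. Section~\ref{sec:lower}
follows the lifting arguments of Garg et al.~\cite{GGKS} and Lovett et
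al.~\cite{LMMPZ}, and uses Janson's inequality as Rossman~\cite{Ros} does. We add
fractional points to handle Farkas lemmas. The new ingredient is the treatment
of wide clauses in Sections~\ref{sec:tight} and~\ref{sec:few}. It is inspired by
the bounds on the boundary of a polytope due to Nazarov~\cite{Naz},
Kane~\cite{Kane}, and O'Donnell et al.~\cite{OST}. These give polynomially small
probabilities for being near one facet. We need exponentially small
probabilities for being near many.

%----------------------------------------
\section{Preliminaries}
%----------------------------------------

In this section, we define the proof system and the hard formulae, and we state
the main theorem. We write $\log$ for the binary logarithm and $\|\cdot\|$ for
the Euclidean norm.

\paragraph*{Literals and Proofs.}
The variables $X=(X_1,\dots,X_n)$ range over $\{0,1\}$. A \emph{literal} is an
inequality $a\cdot X\le b$ with $a\in\mathbb{Z}^n$ and $b\in\mathbb{Z}$. We call
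$a$ its \emph{form}. Its negation is $-a\cdot X\le -b-1$. Propositional literals
are read as $X_i\le 0$ and $X_i\ge 1$. The \emph{conflict} of a clause is the
set of the negations of its literals. A clause is a \emph{theory lemma} if its
conflict has no solution in $[0,1]^n$.

A \emph{refutation} is a sequence of clauses that ends with the empty clause, in
which every clause is an input clause, a theory lemma, or the resolvent
$C_1\lor C_2$ of earlier clauses $C_1\lor\ell$ and $C_2\lor\lnot\ell$. Its
\emph{length} is the number of clauses. Its \emph{weight} is the largest
absolute value of a coefficient in its forms. If unused clauses are deleted from
a refutation of length $S$, then every literal is a pivot or the negation of a
pivot. Thus, we may assume that there are at most $2S$ different literals.

This system contains R(CP). An inference of R(CP) derives $C_1\lor C_2\lor\ell$
from $C_1\lor\ell_1$ and $C_2\lor\ell_2$, where $\ell$ follows from $\ell_1$ and
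$\ell_2$ by a cutting planes rule. In this case
$\lnot\ell_1\lor\lnot\ell_2\lor\ell$ is a theory lemma, so two resolution steps
suffice. The axioms are theory lemmas, false constants are resolved away with
theory lemmas, and weakening can be omitted. The inequality that encodes an
input clause of width $w$ is derived in $O(w)$ steps. None of this increases the
weight.

\paragraph*{The Formulae.}
Throughout, $r$ is a sufficiently large power of two and
\[ k=r/32,\qquad m=r^{10},\qquad K=r^{100},\qquad M=r^{200},\qquad P=r^{700}. \]
We make no attempt to optimise the exponents. There are $K+1$ \emph{pigeons} and
$K$ \emph{colours}. Pigeon $i$ \emph{owns} the \emph{cells} $(i,v)$ for
$v\in[M]$. Pigeons and cells are called \emph{blocks}. The value of a pigeon $i$
is some $v\in[M]$, and we say that it \emph{points to} $(i,v)$. The value of a
cell is a colour. In a partial assignment of values to blocks, a pigeon
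\emph{holds} the colour $h$ if it points to a cell with value $h$. A
\emph{collision} consists of two pigeons that hold the same colour. Every total
assignment has a collision.

Values are written in binary, which takes $N\le r^{301}$ bits for all blocks
together. The formula $F_r$ has $P$ copies of the bits of every block. Every
block also has a \emph{selector} of $\log P$ bits, which chooses the copy that
gives its value. A collision involves two pigeons and two cells. For every
collision and every choice of one copy for each of these four blocks, $F_r$ has
a clause that forbids these copies to be selected and to contain the colliding
values. Thus, $F_r$ is unsatisfiable. It has $n$ variables with
$P\le n\le r^{1002}$, and $n^{O(1)}$ clauses of width $O(\log n)$. There are at
most $n$ pairs of a block and a value.

\begin{theorem}[Lower Bound]\label{thm:main}
There is a constant $\varepsilon>0$ such that for all sufficiently large $r$ and
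all $c\ge1$, every refutation of $F_r$ of weight at most $n^c$ has length at
least
\[ 2^{\,n^{\varepsilon/c^2}/100}\,/\,n^{c+2}. \]
In particular, for every fixed $c$, DAG-like R(CP) refutations of $F_r$ with
coefficients bounded by $n^c$ have $2^{n^{\Omega(1)}}$ lines.
\end{theorem}

\paragraph*{Probability.}
We use the Chernoff and Hoeffding bounds and the following form of Janson's
inequality~\cite[Theorem~2.14]{JLR}. Choose the elements of a finite set
independently at random, and let each event $E_x$ state that all elements of
some non-empty subset are chosen. Let $\mu=\sum_x\Pr[E_x]$. Let $\Delta$ be the
sum of $\Pr[E_x\cap E_{x'}]$ over all ordered pairs whose subsets intersect,
including $x=x'$. Then no event occurs with probability at most
$\exp(-\mu^2/(2\Delta))$.

%----------------------------------------
\section{Restrictions and Conditions}
%----------------------------------------

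We restrict $F_r$ in three steps. First, we fix the selectors by an assignment
$s$. The $N$ bits of the selected copies are then called \emph{active}, and the
bits of the other copies \emph{passive}. Second, we fix the passive bits by an
assignment $z$. Third, we fix the values of most blocks by a restriction $\rho$.
This section describes the third step and the partial information that we will
attach to clauses.

\subsection{Random Restrictions}

Every colour is \emph{live} independently with probability $r/K$. The remaining
colours are given to distinct pigeons uniformly at random. Each of these pigeons
points to a uniformly random one of its cells, and this cell receives the colour
of the pigeon. Every other cell is independently left unassigned with
probability $m/M$, and otherwise receives a uniformly random colour from $[K]$.
Let $\rho$ be the resulting partial assignment. The blocks that $\rho$ does not
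assign are \emph{live}.

Suppose $\rho$ has $r'$ live colours, $n_1$ live cells, and $n_2$ assigned cells
to which no pigeon points. Then it has $r'+1$ live pigeons, and
\begin{equation}\label{eq:prob}
\Pr[\rho]=\Bigl(\frac rK\Bigr)^{r'}\Bigl(1-\frac rK\Bigr)^{K-r'}
\frac{(r'+1)!}{(K+1)!\,M^{K-r'}}
\Bigl(\frac mM\Bigr)^{n_1}\Bigl(\frac{1-m/M}{K}\Bigr)^{n_2}.
\end{equation}
We call $\rho$ \emph{typical} if $r/2\le r'<2r$ and every pigeon owns between
$m/2$ and $2m$ live cells. By the Chernoff bound, this has probability $1-o(1)$.

A partial assignment $\sigma$ to live blocks is \emph{legal} if its pigeons
point to live cells, its cells have live colours, and it has no collision. Then
$\rho\cup\sigma$ has no collision either. A \emph{term} is an assignment to at
most $k$ blocks. It is \emph{compatible} with $\sigma$ if it agrees with
$\rho\cup\sigma$ and its part on the live blocks is legal together with
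$\sigma$.

\subsection{Questions and Forcing}

Fix $s$, $z$, $\rho$, and a finite set $\cF$ of forms. We write a form as
$a=a_A+a_B$, where $a_A$ is the part on the active bits of pigeons. There are
three kinds of \emph{questions}.
\begin{itemize}
\item A live block. An answer assigns a value to it.
\item A live colour $h$. An answer names a live cell $(i,v)$ of a live pigeon.
  It assigns $v$ to $i$ and $h$ to $(i,v)$.
\item A form $a\in\cF$. An answer is a pair of equations $a_A\cdot X=\alpha$ and
  $a_B\cdot X=\beta$ with integers $|\alpha|\le\|a_A\|_1$ and
  $|\beta|\le\|a_B\|_1$.
\end{itemize}
The number $\alpha$ plays the role of the auxiliary variable of a mixed literal
in~\cite{CHN}. A \emph{condition} $\Gamma$ is a set of answers, and
$\sigma(\Gamma)$ is the set of block values in it. A \emph{decision tree} asks a
question at every inner node. The node has a child for every answer that keeps
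the block values on the branch legal. We identify a leaf with the condition on
its branch.

Let $\sigma(\Gamma)$ be legal. A \emph{point} of $\Gamma$ is a vector
$p\in[0,1]^n$ such that
\begin{enumerate}
\item $p$ agrees with $s$ and $z$ and satisfies the equations of $\Gamma$, and
\item for every set $H$ of at most $k$ blocks, the part of $p$ on the active
  bits of $H$ is a convex combination of terms with domain $H$ that are
  compatible with $\sigma(\Gamma)$.
\end{enumerate}
We say that $\Gamma$ \emph{forces} a set of inequalities if all its points
satisfy them. If $\Gamma\subseteq\Gamma'$, then every point of $\Gamma'$ is a
point of $\Gamma$. Hence, forcing is preserved when answers are added.

No point satisfies the conflict of a theory lemma. No point satisfies the
conflict of an input clause either. Otherwise, its active bits on four blocks
would be integral and describe a collision, contrary to the second requirement.

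\subsection{Deciding a Set of Terms}

\begin{lemma}[Switching]\label{lem:switch}
Let $\cT$ be a set of terms and $1\le d\le k$. Except with probability $2^{-d}$,
the restriction $\rho$ is not typical or there is a decision tree with the
following properties. It asks only for blocks and colours. Every branch asks at
most $7d$ questions and assigns at most $7d$ blocks. For the assignment $\sigma$
at any leaf, either some term of $\cT$ is contained in $\rho\cup\sigma$, or no
term of $\cT$ is compatible with $\sigma$.
\end{lemma}

\begin{proof}
We construct a canonical tree and encode the restrictions for which it is too
large.

\paragraph{Construction.}
A legal assignment $\pi$ is \emph{closed} if its pigeons point to cells of
$\pi$, the owners of its cells are assigned by $\rho\cup\pi$, and the colours of
its cells are held in $\pi$. We order $\cT$ and proceed in stages. Before stage
$j$ the answers form a closed assignment
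$\pi_{<j}=\pi_1\cup\dots\cup\pi_{j-1}$.

Let $\xi_j$ be the first term that is compatible with $\pi_{<j}$. We stop if
there is none, or if $\xi_j\subseteq\rho\cup\pi_{<j}$. Otherwise, let
$\sigma_j$ be the part of $\xi_j$ on its $t_j\ge1$ blocks that are still
unassigned. Since $\pi_{<j}$ is closed, no pigeon of $\sigma_j$ points to a cell
of $\pi_{<j}$. If a pigeon of $\sigma_j$ points to an uncoloured cell, we add
this cell to $\sigma_j$ with a colour that keeps $\pi_{<j}\cup\sigma_j$ legal.
This is possible as long as $\pi_{<j}$ has at most $7d$ blocks, because
$7d+k<r/2$. Now $\sigma_j$ has at most $t_j$ cells. We ask for
\begin{enumerate}
\item the blocks of $\sigma_j$,
\item the unassigned owners of the cells of $\sigma_j$,
\item the unassigned cells to which the pigeons of steps 1 and 2 point, and
\item every colour that is held in $\sigma_j$ or was given to a cell in step 1,
  unless it is already held on the branch.
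\end{enumerate}
Let $\pi_j$ consist of the answers. Steps 1 and 2 assign at most $t_j$ pigeons.
Step 4 asks at most $2t_j$ questions, each of which assigns a new pigeon and a
new cell. So $\pi_j$ has at most $3t_j$ pigeons and at most $7t_j$ blocks, and
$\pi_{<j}\cup\pi_j$ is closed.

The tree is as required unless some branch reaches a stage $u$ with
$t=t_1+\dots+t_u\ge d$. In that case we take the first such stage on this branch
and set $\rho^*=\rho\cup\sigma_1\cup\dots\cup\sigma_u$.

\paragraph{Weight.}
The assignments $\sigma_j$ have disjoint domains by step 1, and they hold
different colours by step 4. Hence, $\rho^*$ is a possible restriction. It
arises from $\rho$ by at least $t/2$ operations, each of which assigns either a
pigeon together with its cell, or a single cell. By (\ref{eq:prob}), these
multiply the probability by at least $(K-r)/(2r^2m)$ and $(M-m)/(mK)$,
respectively. Both factors exceed $r^{80}$, so $\Pr[\rho^*]\ge r^{40t}\Pr[\rho]$.

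\paragraph{Decoding.}
We recover $\rho$ from $\rho^*$ and some advice. The advice first gives
$t_1,\dots,t_u$, for which there are at most $2^t$ choices. Suppose we know
$\pi_{<j}$ and
\[ \rho_j=\rho\cup\pi_{<j}\cup\sigma_j\cup\dots\cup\sigma_u . \]
The part of $\rho_j$ outside $\rho$ is legal. So every term contained in
$\rho_j$ is compatible with $\pi_{<j}$, and $\xi_j$ is the first term contained
in $\rho_j$. The advice marks the $t_j$ relevant blocks of $\xi_j$, with at most
$k^{t_j}$ choices. This determines $\sigma_j$ and
$\rho'=\rho_j\setminus\sigma_j$.

For $j<u$ the advice also describes $\pi_j$. A pigeon of $\pi_j$ is one of the
at most $2r$ pigeons that are unassigned in $\rho'$. It points to one of its at
most $2m$ cells that are unassigned in $\rho'$. Every colour in $\pi_j$ is held
in $\pi_{<j}$ or is not held in $\rho'$, and there are at most $2r$ such
colours. The remaining cells of $\pi_j$ are cells of $\sigma_j$. This gives at
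most $(8r^2m+1)^{3t_j}(2r)^{t_j}$ choices, and we obtain
$\rho_{j+1}=\rho'\cup\pi_j$.

In the end we know all $\sigma_j$ and hence $\rho$. For a given $t$ the advice
has at most $r^{39t}$ values. Therefore, the probability of failure is at most
$\sum_{t\ge d}r^{-t}\le2^{-d}$.
\qed
\end{proof}

%----------------------------------------
\section{Nearly Tight Inequalities}\label{sec:tight}
%----------------------------------------

This section is independent of the formulae $F_r$. We show that, on average,
only a constant number of substantially different inequalities are nearly tight
at a point of a polytope. The geometric reason is that the outward normal cones
at different points of a convex set are disjoint. We imitate this on the cube by
a monotone coupling.

For a real vector $u$, let $\clip(u)$ be the vector with the entries
$\max(-1,\min(1,u_i))$. Clipping allows us to treat forms with very large
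entries.

\begin{lemma}[Packing]\label{lem:pack}
Let $D\ge2$ be an integer and $V,\eta\ge1$. Consider at most $2^D$ real
inequalities $u_j\cdot z\le b_j$ on a Boolean cube. Write $\bar u_j=\clip(u_j)$
and $\slk_j(z)=b_j-u_j\cdot z$, and assume $\|\bar u_j\|^2\le V$ for all $j$. If
$z$ satisfies all inequalities, let $\nu(z)$ be the largest size of a set of
indices $j$ with $\slk_j(z)\le\eta$ in which any two satisfy
\[ \|\bar u_j-\bar u_{j'}\|^2>10^4\,\eta\,D^4\sqrt V . \]
Otherwise, let $\nu(z)=0$. Then $\Pr[\nu(z)\ge t]\le17/t$ for uniformly random
$z$ and every $t>0$.
\end{lemma}

\begin{proof}
Let $\lambda=1/(8\sqrt{DV})$ and $\theta=\sqrt{40\eta D/\lambda}$. The
\emph{distance} of $j$ and $j'$ is $\|\bar u_j-\bar u_{j'}\|$. The indices
counted by $\nu(z)$ have pairwise distance greater than $4D\theta$.

We select local representatives with exponential clocks and ball growing, as in
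low-diameter decompositions~\cite{MPX}. Let $\zeta_j$ be independent exponential
random variables with mean 1, and let $f_j(z)=\slk_j(z)+\eta\ln\zeta_j$. We say
that $j$ \emph{wins} at $z$ if $z$ satisfies all inequalities,
$\slk_j(z)\le2\eta D$, and $f_j(z)<f_{j'}(z)$ for all $j'\ne j$ within distance
$\theta$ of $j$.

\paragraph{Many winners.}
Let $z$ satisfy all inequalities and let $\slk_{j_0}(z)\le\eta$. Give the index
$j$ the weight $\omega_j=e^{-\slk_j(z)/\eta}\le1$. Let $J_i$ be the set of
indices within distance $i\theta$ of $j_0$. The weight of $J_0$ is at least
$1/e$ and the weight of $J_{D+2}$ is at most $2^D$. So for some $i\le D+1$ the
set $J_i$ has at least half the weight of $J_{i+1}$.

The variable $e^{f_j(z)/\eta}$ is exponential with rate $\omega_j$. Hence, the
index that minimises $f_j(z)$ on $J_{i+1}$ is distributed in proportion to the
weights. It lies in $J_i$ with probability at least $1/2$. Its slack exceeds
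$2\eta D$ with probability at most $e\,2^De^{-2D}\le1/4$. Thus, with probability
at least $1/4$ there is a winner within distance $2D\theta$ of $j_0$. These
neighbourhoods are disjoint for the indices counted by $\nu(z)$, so
\begin{equation}\label{eq:many}
\sum_j\Pr_\zeta[\,j\text{ wins at }z\,]\ge\nu(z)/4 .
\end{equation}

\paragraph{Few winners.}
Choose $g_i\in[0,1]$ independently and uniformly for all coordinates $i$. Define
the point $z^j$ by setting $z^j_i=1$ if and only if
$g_i>1/2+\lambda\bar u_{j,i}$. For $j\neq j'$, let $G$ be the sum of
$|\bar u_{j,i}-\bar u_{j',i}|$ over the coordinates in which $z^j$ and $z^{j'}$
differ. Clipping is monotone and does not increase differences. So
$(u_j-u_{j'})\cdot(z^j-z^{j'})\le-G$, coordinate by coordinate. Equivalently,
\begin{equation}\label{eq:swap}
\slk_j(z^{j'})+\slk_{j'}(z^j)\le\slk_j(z^j)+\slk_{j'}(z^{j'})-G .
\end{equation}

Suppose that $j$ wins at $z^j$ and $j'$ wins at $z^{j'}$. If their distance is
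at most $\theta$, then $f_j(z^j)<f_{j'}(z^j)$ and $f_{j'}(z^{j'})<f_j(z^{j'})$.
The sum of these inequalities contradicts (\ref{eq:swap}). So their distance
exceeds $\theta$. The left side of (\ref{eq:swap}) is non-negative, which gives
$G\le4\eta D$. But $G$ is a sum of independent variables in $[0,2]$ with mean
$\lambda\|\bar u_j-\bar u_{j'}\|^2>40\eta D$. By the Chernoff bound,
$G\le4\eta D$ has probability at most $e^{-40D/16}$. The size of a set is at
most one plus the number of its pairs. Therefore,
\begin{equation}\label{eq:few}
\sum_j\Pr_{g,\zeta}[\,j\text{ wins at }z^j\,]\le1+2^{2D}e^{-5D/2}\le2 .
\end{equation}

\paragraph{Comparison.}
The density of $z^j$ with respect to the uniform distribution is
$\prod_i\bigl(1+2\lambda\bar u_{j,i}(1-2z_i)\bigr)$. Since $\ln(1+x)\ge x-x^2$
for $|x|\le1/2$, its logarithm is at least
$2\lambda\sum_i\bar u_{j,i}(1-2z_i)-1/16$. By Hoeffding's bound, the first
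summand is below $-1/2$ for at most an $e^{-2D}$ fraction of all $z$. So outside
a set $Z$ of measure at most $2^{-D}$, all the densities are at least $1/2$. Now
(\ref{eq:many}) and (\ref{eq:few}) give
$\mathbb{E}[\nu(z)\cdot1_{z\notin Z}]\le16$. Markov's inequality yields
$\Pr[\nu(z)\ge t]\le16/t+2^{-D}$. The claim follows because $\nu(z)\le2^D$.
\qed
\end{proof}

%----------------------------------------
\section{Deciding a Conflict with Few Auxiliary Values}\label{sec:few}
%----------------------------------------

We now combine the two lemmas. Lemma~\ref{lem:switch} handles the large
coefficients on active bits, and Lemma~\ref{lem:pack} handles the literals that
the small coefficients could still falsify.

\begin{example}
Let $a\cdot X=\sum_iX_i$, and consider a conflict with the literals
$a\cdot X+X_i-X_j\le b$ for many pairs $(i,j)$. Usually the passive bits put
$a\cdot X$ far from $b$, and then they decide all literals. With polynomially
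small probability they put it close to $b$. This is far too likely for a union
bound over an exponentially long proof. But in this case one question gives the
value $v$ of $a\cdot X$. It reduces every literal to $X_i-X_j\le b-v$, which
concerns at most two blocks.
\end{example}

In general the remainders are not so simple, and we need several levels of
reduction. For given $S,W\ge1$, let $L$ be the least integer with $r^L>nW$, and
let $\Lambda=\lceil100\log(nSW)\rceil$. We assume
\begin{equation}\label{eq:hyp}
\Lambda^{(L+2)^2}\le r^{1/4}.
\end{equation}
A \emph{system} is a set of literals.

\begin{theorem}[Few Questions]\label{thm:few}
Consider at most $S$ systems with at most $2S$ different literals in total, all
with coefficients of absolute value at most $W$. Assume (\ref{eq:hyp}). Then
there are $s$, $z$, a typical $\rho$, and a set $\cF$ containing the forms of
these literals such that the following holds.
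\begin{enumerate}
\item All questions together have at most $2^{\sqrt r}$ answers.
\item Every given system has a decision tree of height at most
  $\Lambda^{2L+3}\le r^{1/4}$ in which each leaf either forces the whole system,
  or forces $a\cdot X>b$ for one of its literals $a\cdot X\le b$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the levels $l=0,\dots,L$ we define
\begin{gather*}
\tau_l=nW/r^l,\qquad \delta_l=N\lfloor\tau_l\rfloor,\qquad
D_l=\Lambda^{2l+1},\qquad \kappa_l=\Lambda^{2l+2},\\
w_0=r^{620},\qquad w_{l+1}=3\kappa_l^2w_l .
\end{gather*}
Note that $\delta_L=0$ and $\kappa_0\cdots\kappa_{L-1}=\Lambda^{L(L+1)}$. By
(\ref{eq:hyp}) we have $w_L\le r^{621}$.

Let $\cF$ consist of all sums of at most $\Lambda^{L(L+1)}$ given forms and
their negatives. Then $|\cF|\le(4S+1)^{\Lambda^{L(L+1)}}\le2^{r^{1/4}}$. For
$a\in\cF$ there are at most $n^2W$ integers of absolute value at most
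$\|a\|_1$. So there are at most $2n+|\cF|(n^2W)^2\le2^{\sqrt r}$ answers.

\paragraph{Choosing the selectors.}
A block is \emph{heavy} for a form $a$ at level $l$ if one of its active bits
has $|a_i|>\tau_l$. Suppose that at most $r^{622}$ bits in all copies together
have $|a_i|>\tau_l$. For random selectors, the blocks are heavy independently,
and the expected number of heavy blocks is at most $r^{622}/P\le1/2$. So there
are $k$ or more with probability at most $2^{-k}$. Since $(L+1)|\cF|2^{-k}<1$,
we can fix $s$ such that this happens for no $a\in\cF$ and no $l$. Define
\[ \mass_l(a)=\sum_{i\text{ passive}}\min(1,a_i^2/\tau_l^2). \]
If $\mass_l(a)\le w_l$, then at most $w_l+N\le r^{622}$ bits in the copies have
$|a_i|>\tau_l$. Hence, such a form $a\in\cF$ has fewer than $k$ heavy blocks at
level $l$.

\paragraph{Derived systems.}
The given systems have level 0. Let $\Sigma$ be a system of level $l<L$, and let
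$T=(a_1,\dots,a_q)$ be a list of $q<\kappa_l$ of its forms. A literal
$a\cdot X\le b$ of $\Sigma$ is \emph{reducible by $T$} if there are
$\epsilon_1,\dots,\epsilon_q\in\{-1,0,1\}$ with
\[ \mass_{l+1}\Bigl(a-\sum_j\epsilon_ja_j\Bigr)\le w_{l+1}. \]
We fix such signs for every reducible literal. For integers $v_j$ with
$|v_j|\le\|a_j\|_1$, the \emph{reduct} of the literal is
$(a-\sum_j\epsilon_ja_j)\cdot X\le b-\sum_j\epsilon_jv_j$. Under the equations
$a_j\cdot X=v_j$ it is equivalent to the literal. The reducts of all reducible
literals form a system $\Sigma(T,v)$ of level $l+1$.

By induction, a system of level $l$ has at most $2S$ literals. Its forms are
sums of at most $\kappa_0\cdots\kappa_{l-1}$ signed given forms, so they belong
to $\cF$, and they satisfy $\mass_l(a)\le w_l$. There are at most $2^{D_l}$
systems of level $l$, because $S\le2^{D_0}$ and
$2^{D_l}(2Sn^2W+1)^{\kappa_l}\le2^{D_{l+1}}$. None of these systems depends on
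$z$ or $\rho$.

Let $a\cdot X\le b$ be a literal in a system $\Sigma$ of level $l$, and let
$\xi$ be a term whose domain is the set of its heavy blocks. Let $e(\xi)$ be the
value of $a\cdot X-b$ under $s$, $z$, and $\xi$, where all other active bits are
set to zero. Changing these other bits within $[0,1]$ changes the value by at
most $\delta_l$. Let $\cT(\Sigma,z)$ be the set of terms with $e(\xi)>\delta_l$,
taken over all literals of $\Sigma$.

For a legal $\sigma$, let $e^*$ be the maximum of $e(\xi)$ over the terms $\xi$
that are compatible with $\sigma$, or $-\infty$ if there are none. The literal
is \emph{critical} if $e^*>-\delta_l$. A sequence of literals is
\emph{independent} if none of them is reducible by the forms of its
predecessors. We call $z$ \emph{bad} for $(\Sigma,\rho,\sigma)$ if all literals
of $\Sigma$ have $e^*\le\delta_l$ and there is an independent sequence of
$\kappa_l$ critical literals.

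\paragraph{Bad assignments are rare.}
Fix $\Sigma$ of level $l<L$, $\rho$, and $\sigma$. We claim that a uniformly
random $z$ is bad with probability at most $17\cdot2^{-\kappa_l}$.

As a function of $z$, a finite $e^*$ is affine, and its linear part is the
passive part of the form. For every set $J$ of at most $\kappa_l$ literals with
finite $e^*$, we add up the inequalities $e^*\le\delta_l$ and divide by
$\tau_l$. This gives at most $(2S+1)^{\kappa_l}\le2^r$ inequalities
$u_J\cdot z\le b_J$. The function $u\mapsto\|\clip(u)\|$ is subadditive, so
$\|\clip(u_J)\|^2\le V:=\kappa_l^2w_l$. We apply Lemma~\ref{lem:pack} with $D=r$
and $\eta=rN$.

A bad $z$ satisfies all these inequalities. The $2^{\kappa_l}$ subsets of its
independent sequence have slack at most $2\kappa_l\delta_l/\tau_l\le\eta$. Let
$J\ne J'$ be two of these subsets. Up to sign, the difference of their sums of
forms is one form of the sequence minus a signed sum of its predecessors. By
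independence and $\tau_{l+1}=\tau_l/r$,
\[ \sum_i\min\bigl(1,r^2(u_{J,i}-u_{J',i})^2\bigr)>w_{l+1}=3V. \]
There are at most $2V$ coordinates in which clipping changes $u_J$ or $u_{J'}$.
They contribute at most $2V$ to this sum. Hence,
\[ \|\clip(u_J)-\clip(u_{J'})\|^2>V/r^2\ge10^4\,\eta\,r^4\sqrt V, \]
where we use $\sqrt V\ge r^{310}$ and $N\le r^{301}$. Thus
$\nu(z)\ge2^{\kappa_l}$, and the claim follows.

\paragraph{Choosing $z$ and $\rho$.}
We choose $z$ and $\rho$ independently at random. For fixed $z$, we apply
Lemma~\ref{lem:switch} with $d=2D_l$ to the sets $\cT(\Sigma,z)$ of all systems
of level $l$. The total probability of failure is at most $2^{-D_l}$.

For fixed $\rho$, there are at most $(n+1)^{14D_l}$ legal assignments $\sigma$
to at most $14D_l$ blocks. Since $\kappa_l\ge100D_l\log n$, the probability that
$z$ is bad for such a $\sigma$ and some system of level $l<L$ is at most
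\[ 2^{D_l}(n+1)^{14D_l}\cdot17\cdot2^{-\kappa_l}\le2^{-D_l}. \]
The sum of all these probabilities is $o(1)$. We fix $z$ and a typical $\rho$
for which none of the failures occurs.

\paragraph{The tree.}
We start with a given system. For a system $\Sigma$ of level $l$, we run the
tree for $\cT(\Sigma,z)$ and omit answers that are not legal together with
earlier ones. Let $\sigma_l$ be the assignment at the leaf of this tree. There
are three cases.
\begin{enumerate}
\item If a term of $\cT(\Sigma,z)$ is contained in $\rho\cup\sigma_l$, we stop.
\item Otherwise, all literals have $e^*\le\delta_l$ with respect to $\sigma_l$.
  If none is critical, we stop. For $l=L$ none is critical, since $\delta_L=0$.
\item Otherwise, let $T$ be the list of forms of a maximal independent sequence
  of critical literals. As $z$ is not bad, $T$ has fewer than $\kappa_l$
  members. Every critical literal is reducible by $T$. We ask for the forms in
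  $T$, obtain their values $v$, and continue with $\Sigma(T,v)$.
\end{enumerate}
The height is at most $\sum_{l\le L}(14D_l+\kappa_l)\le\Lambda^{2L+3}$.

\paragraph{Correctness.}
Let $p$ be a point of a leaf, and let $a\cdot X\le b$ be a literal of the system
of level $l$ on this branch. By the definition of a point, $a\cdot p-b$ is
within $\delta_l$ of a convex combination of numbers $e(\xi)$, where the terms
$\xi$ are compatible with $\sigma_l$.

Suppose the branch ends in the first case with a term $\xi$. Then $\xi$ is the
only compatible term with its domain, so $p$ violates the corresponding literal.
This literal is an iterated reduct of a given literal, and $p$ satisfies the
equations on the branch. So $p$ violates that given literal.

Suppose the branch ends in the second case. At every level, $p$ satisfies the
literals that are not critical. A critical literal has a reduct at the next
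level, and $p$ satisfies the literal if it satisfies the reduct. The last level
has no critical literals. By backward induction, $p$ satisfies the given system.
\qed
\end{proof}

%----------------------------------------
\section{The Lower Bound}\label{sec:lower}
%----------------------------------------

Fix $s$, $z$, $\rho$, and $\cF$ as in Theorem~\ref{thm:few}, and let
$Q=r^{1/4}$. We show that questions can be answered forever, provided that at
most $3Q$ answers are remembered at any time. A condition with at most $3Q$
answers is called \emph{small}. There are at most
$(2^{\sqrt r}+1)^{3Q}\le2^r$ small conditions.

\subsection{Safe Conditions}

Let $\cX$ be the set of all ways to let the live pigeons point to live cells.
Let $\cY$ be the set of all colourings of the live cells with live colours.
Together with $s$, $z$, and $\rho$, a pair $(x,y)\in\cX\times\cY$ determines a
vector in $\{0,1\}^n$. The pairs that satisfy a condition $\Gamma$ form a
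product $\cX_\Gamma\times\cY_\Gamma$. The first factor is given by the values of
pigeons and of the parts $a_A$, and the second by the values of cells and of the
parts $a_B$. Densities refer to the uniform measures on $\cX$ and $\cY$.

A \emph{piece} is a non-empty set $U\subseteq\cX$ together with a set $I$ of at
most $r/8$ live pigeons, called \emph{fixed}. We require that all $x\in U$ agree
on $I$, and that every assignment to $j$ live pigeons outside $I$ has frequency
at most $r^{-5j}$ in $U$.

Let $U_0\subseteq\cX$ be non-empty. Take a maximal set $I$ on which some
assignment has frequency at least $r^{-5|I|}$ in $U_0$. By maximality, the
elements of $U_0$ with this assignment satisfy the frequency requirement of a
piece. They have density at most $(2/m)^{|I|}$, so $U_0$ has density at most
$(2/r^5)^{|I|}$. Consequently, every set of density greater than $2^{-2r}$
contains a piece, and every set of density at least $1/2$ contains a piece with
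$I=\emptyset$.

We now delete some elements, starting from $\cX^*=\cX$ and $\cY^*=\cY$.
\begin{itemize}
\item While there are a small $\Gamma$ and an $x\in\cX_\Gamma\cap\cX^*$ that
  lies in no piece contained in $\cX_\Gamma\cap\cX^*$, we delete $x$ from
  $\cX^*$ and charge it to $\Gamma$.
\item While there are a small $\Gamma$ and a colouring of at most $r/8$ cells
  whose extensions in $\cY_\Gamma\cap\cY^*$ form a non-empty set of density less
  than $2^{-r^2}$, we delete this set from $\cY^*$.
\end{itemize}
The elements charged to one $\Gamma$ contain no piece. Otherwise, the whole
piece would still have been present when its first element was deleted. So the
first process deletes a set of density at most $2^r2^{-2r}$. The second process
uses every pair of a condition and a colouring at most once, so it deletes a set
of density at most $2^r(n+1)^{r/8}2^{-r^2}$. Hence, $\cX^*$ and $\cY^*$ have
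density at least $1/2$.

A small condition $\Gamma$ is \emph{safe} if there are a piece
$U\subseteq\cX_\Gamma\cap\cX^*$ and a colouring $y\in\cY_\Gamma\cap\cY^*$ under
which the fixed pigeons of $U$ hold distinct colours.

\begin{lemma}[Safe Conditions]\label{lem:safe}
\begin{enumerate}
\item The empty condition is safe, and subsets of safe conditions are safe.
\item If $\Gamma$ is safe, then $\sigma(\Gamma)$ is legal and $\Gamma$ has a
  point.
\item If $\Gamma$ is safe and $|\Gamma|\le3Q-1$, then every question has an
  answer whose addition to $\Gamma$ gives a safe condition.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim holds because $\cX^*$ contains a piece without fixed pigeons,
and because a witness for a condition is a witness for its subsets. For the
other claims, let $U$, $I$, and $y$ witness that $\Gamma$ is safe. We call the
colours held by the pigeons in $I$ \emph{used}. Let $Y$ be the set of colourings
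in $\cY_\Gamma\cap\cY^*$ that agree with $y$ on the cells to which these pigeons
point. By the second deletion process, $Y$ has density at least $2^{-r^2}$.

\paragraph{Existence of a point.}
Every pigeon assigned by $\Gamma$ is constant on $U$ and therefore lies in $I$.
Hence, $\sigma(\Gamma)$ is legal.

Call a live cell \emph{blocked} if $\Gamma$ assigns it, or if more than half of
the colourings in $Y$ give it a used colour. At most a quarter of the live
colours are used. So the colour of a cell of the second kind has relative
entropy at least $\frac12\log2+\frac12\log\frac23>\frac15$ with respect to the
uniform distribution. By subadditivity of entropy, the sum of these relative
entropies over all live cells is at most $r^2$. Thus, at most $6r^2$ cells are
blocked. Let $U'$ consist of those $x\in U$ in which no pigeon outside $I$
points to a blocked cell. Then $|U'|\ge(1-6r^{-3})|U|\ge|U|/2$.

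Let $p$ be the average of the vectors determined by $U'\times Y$. It agrees with
$s$ and $z$ and satisfies the equations of $\Gamma$. Let $H$ be a set of at most
$k$ blocks. We construct a random term on $H$ that is always compatible with
$\sigma(\Gamma)$, and in which every single block has the same distribution as
under $U'\times Y$. Its expectation is then the required part of $p$.

Consider the cells $(i,v)\in H$ such that $i\in H$ is a live pigeon outside $I$
that points to $(i,v)$ with positive probability. There are at most $k$ such
cells, and each of the probabilities is at most $2r^{-5}$. So we can choose
pairwise disjoint events $E_{i,v}$ with these probabilities. We let $i$ point to
$(i,v)$ exactly on $E_{i,v}$. On this event we give $(i,v)$ a colour that is not
used. This is consistent with its distribution, because the cell is not blocked.
The remaining probability of every block is distributed arbitrarily.

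Every outcome agrees with $\rho\cup\sigma(\Gamma)$, since these blocks are
constant on $U'\times Y$. In its union with $\sigma(\Gamma)$, a pigeon in $I$
can only hold its own used colour. At most one other live pigeon holds a colour,
and this colour is not used. So every outcome is compatible with
$\sigma(\Gamma)$.

\paragraph{Extension.}
If the question is a used colour, we answer with the pigeon of $I$ that holds it
and keep the witness. If it is another colour $h$, we pick a live pigeon
$i_1\notin I$, and we will answer with the cell to which $i_1$ points. For a
block or a form, we will answer with its actual value. In each of these
remaining cases the answer has a part that depends only on $x$ and a part that
depends only on $y$. Choose $Y'\subseteq Y$ of density at least $2^{-2r^2}$ on
which the second part is constant.

Every $x\in U$ now determines an extended condition $\Gamma_x$, which is small,
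and $x\in\cX_{\Gamma_x}\cap\cX^*$. By the first deletion process, $x$ lies in a
piece $U_x\subseteq\cX_{\Gamma_x}\cap\cX^*$. Let $I_x$ be its set of fixed
pigeons. At least $3r/8$ live pigeons are outside $I$ and different from $i_1$.
One of them, say $i_0$, belongs to $I_x$ for at most a third of all $x\in U$.
Let $U''=\{x\in U: i_0\notin I_x\}$.

There are $r'$ live colours and $r'$ live pigeons other than $i_0$. So we can
choose a live colour $h_i$ for every live pigeon $i\notin I$ such that the
colours $h_i$ with $i\ne i_0$ are distinct and not used. For a colour question
we also require $h_{i_1}=h$. For $x\in U''$ and uniformly random $y'\in\cY$, let
$E_x$ be the event that every live pigeon $i\notin I$ holds $h_i$ under
$(x,y')$.

The live cells of such a pigeon $i$ get the colour $h_i$ independently with
probability $1/r'$, so Janson's inequality applies. Two random elements of $U''$
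agree on a given set of $j$ live pigeons outside $I$ with probability at most
$2r^{-5j}$. Hence,
\[ \frac{\Delta}{\mu^2}\le\sum_{j\ge1}\binom{2r}{j}\,2r^{-5j}(2r)^j
   \le\frac{16}{r^3}. \]
The probability that no $E_x$ occurs is at most $e^{-r^3/32}<2^{-2r^2}$. So some
$y'\in Y'$ satisfies $E_x$ for some $x\in U''$. Then
$y'\in\cY_{\Gamma_x}\cap\cY^*$. Under $(x,y')$ all live pigeons except $i_0$
hold distinct colours, and $i_0\notin I_x$. Thus, $U_x$ and $y'$ witness that
$\Gamma_x$ is safe.
\qed
\end{proof}

\subsection{Walking through the Refutation}

\begin{proof}[of Theorem~\ref{thm:main}]
Consider a refutation of length $S$ and weight at most $W=n^c$, and suppose that
(\ref{eq:hyp}) holds. We apply Theorem~\ref{thm:few} to the conflicts of its
clauses. Then we walk backwards through the refutation and maintain a safe
condition $\Gamma$ with $|\Gamma|\le Q$ that forces the conflict of the current
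clause. We start with the empty clause and the empty condition.

Suppose the current clause is the resolvent of $C_1\lor\ell$ and
$C_2\lor\lnot\ell$. By Lemma~\ref{lem:safe}, we can extend $\Gamma$ to a safe
condition $\Gamma'$ that answers the form of $\ell$. This form has the same
integer value at all points of $\Gamma'$. So $\Gamma'$ forces $\ell$ or
$\lnot\ell$, and hence it forces the conflict of one premise $C$.

We follow the decision tree for the conflict of $C$, starting from $\Gamma'$ and
always adding an answer that keeps the condition safe. At most $2Q+1\le3Q$
answers are involved, and safe conditions have legal block values. So we reach a
leaf $\Gamma''$ such that $\Gamma'\cup\Gamma''$ is safe. This union has a point.
The point satisfies the conflict of $C$, and it is also a point of $\Gamma''$.
Therefore, $\Gamma''$ cannot force the violation of a literal of this conflict.
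By Theorem~\ref{thm:few}, it forces the whole conflict. It is safe and has at
most $Q$ answers, so we continue with $C$ and $\Gamma''$.

Every step moves to an earlier clause. So we arrive at an input clause or a
theory lemma whose conflict is satisfied by a point. This is impossible.

Hence, (\ref{eq:hyp}) is false. From $n\le r^{1002}$ we get $L+2\le2007c$, and
thus
\[ \lceil100\log(nSW)\rceil>r^{1/(4(L+2)^2)}\ge n^{\varepsilon/c^2}
   \qquad\text{for }\varepsilon=\frac{1}{4\cdot1002\cdot2007^2}. \]
This gives the stated bound on $S$. The claim about R(CP) follows from the
simulation in Section~2, which increases the length by a factor $O(\log n)$.
\qed
\end{proof}

%----------------------------------------
\section{Conclusion and Future Work}
%----------------------------------------

We proved that resolution over linear inequalities with polynomially bounded
coefficients needs exponentially long refutations of an explicit family of CNF
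formulae. A clause of such a proof may contain exponentially many mixed
literals. After a restriction, convexity lets us replace them by a few block
values and the values of a few linear forms. Clause learning, cuts, and branches
on general linear forms with such coefficients therefore cannot make these
formulae easy, even in combination.

The bound on the coefficients enters through the number $L$ of levels. Each
level lowers the scale by a polynomial factor, and the union bound over the
answers makes the next level more expensive. Our argument therefore says nothing
about coefficients of exponential magnitude, and the lower bound problem for
unrestricted R(CP) stays open. It also does not cover solvers that introduce new
variables, or clauses over arbitrary linear equations, whose conflicts are not
convex. Finally, it would be interesting to prove the bound for formulae without
selectors, such as random CNF formulae.

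\end{document}
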